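\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\G{{\Gamma}}
\newcommand\inv{^{-1}}
\newcommand\fr{\mathfrak}
\newcommand\ab{^{\mathrm{ab}}}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemmadef}[theorem]{Lemma/Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmH}{Theorem H}
\newtheorem*{thmN}{Theorem N}

\begin{document}
\title{Nilpotent Bundles and Polycyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nilradical of a unimodular triangulable Lie group, together with its grading by weights, is a quasi-isometry invariant. This gives the complete quasi-isometry classification of arithmetic polycyclic groups, and more generally of all semi-direct products of a nilpotent group with $\Z^k$ acting semisimply. The proof reduces the problem to two recent results, the bounded height theorem and the quasi-isometric rigidity of nilpotent groups.
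\end{abstract}

\maketitle

\section*{Introduction}

A Lie group is \textbf{triangulable} if it is isomorphic to a closed connected group of real upper triangular matrices. Every polycyclic group is quasi-isometric to a unimodular triangulable group \cite{C1}, and Cornulier \cite{C2} conjectures that quasi-isometric triangulable groups are isomorphic. Such a group $G$ is a coarse bundle, in the sense of Whyte \cite{Wh}, whose fiber is the nilradical $N$ and whose base is the vector space $W=G/N$. The problem is to recover the algebra of the bundle from its large scale dynamics.

For Abelian fibers over a line, Farb and Mosher \cite{FM} showed that the absolute Jordan form is the invariant. Eskin, Fisher and Whyte \cite{EFW} and Peng \cite{Pe} proved that quasi-isometries of many Abelian-by-Abelian groups respect the bundle. Non-Abelian fibers with no neutral directions are studied in \cite{CS,DFX,Fe}. Two general results have now appeared.

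\begin{thmH}[\cite{O}, ``Uniform bounded height'']
Let $G$ be unimodular and triangulable, with projection $\pi:G\to W$. For every quasi-isometry $f:G\to G$ there is $A\in GL(W)$ such that $\pi\circ f-A\circ\pi$ is bounded.
\end{thmH}

\begin{thmN}[see {\cite[\S1.3]{MY}}]
Quasi-isometric simply connected nilpotent Lie groups are isomorphic.
\end{thmN}

Theorem H is used in \cite{O} to show that a group quasi-isometric to a polycyclic group is virtually polycyclic. It does not say which polycyclic groups are quasi-isometric to each other. Theorem N is attributed by Manin and Young to two recent AI-generated papers, references 15 and 16 of \cite{MY}. We have not been able to consult those papers. We use only the statement above, and only in Lemma \ref{marking}.

Together these theorems show that $N$ is a quasi-isometry invariant. We recover the dynamics on it. The Lie algebra of $N$ is a sum of generalized weight spaces $\fr n_\alpha$, $\alpha\in W^*$, for a Cartan subgroup of $G$. Let $G^{ss}=N\rtimes W$, where $w$ acts on $\fr n_\alpha$ by the scalar $e^{\alpha(w)}$.

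\begin{theorem}\label{main}
If the unimodular triangulable groups $G_1$ and $G_2$ are quasi-isometric, then $G_1^{ss}$ and $G_2^{ss}$ are isomorphic.
\end{theorem}

Call $G$ \textbf{almost algebraic} if $\fr n$ has an Abelian complement which acts diagonalizably. This holds when $G$ is the identity component of a real algebraic group, and it implies $G\cong G^{ss}$.

\begin{corollary}\label{algebraic}
Unimodular almost algebraic triangulable groups are quasi-isometric if and only if they are isomorphic.
\end{corollary}

Here is the statement for discrete groups. Let $\Lambda$ be a lattice in a simply connected nilpotent group $L$, and let $\varphi$ be an action of $\Z^k$ on $\Lambda$ which is semisimple on the Lie algebra of $L$. Replacing eigenvalues by their absolute values gives an action $|\varphi|$ on $L$, which extends to $\R^k$.

\begin{corollary}\label{discrete}
Two such groups $\Lambda\rtimes_\varphi\Z^k$ are quasi-isometric if and only if the corresponding Lie groups $L\rtimes_{|\varphi|}\R^k$ are isomorphic.
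\end{corollary}

Every arithmetic polycyclic group is virtually of this form. There is no restriction on the nilpotency class, on $k$, or on the weights. In particular the neutral part $\fr n_0$ may be any nilpotent Lie algebra, and opposite weight spaces may bracket into it. Unimodularity is needed only for Theorem H. The underlying result about bundles is the following, with terms defined in section \ref{sec:bundles}.

\begin{theorem}\label{fibered}
If two groups over $W$ are quasi-isometric over $W$, then there is an isomorphism $\fr n\to\fr n'$ of their fibers which takes $\fr n_\alpha$ to $\fr n'_\alpha$ for every $\alpha$.
\end{theorem}

This falls short of Cornulier's conjecture for all polycyclic groups, since we do not recover the unipotent part of the action of $W$. See Question \ref{open}.

The difficulty is that the isomorphism in Theorem N has no stated relation to the quasi-isometry, so nothing forces it to respect weights. In sections \ref{sec:bundles} and \ref{sec:fiber} we find a quasi-isometry which is close to an isomorphism modulo a normal subgroup $M$ whose non-zero weight spaces are central in $M$. In section \ref{sec:quotient} we apply Theorem N to larger groups which record the quotient by $M$. The resulting isomorphism can fail to respect weights only on an Abelian semi-direct factor, and there it can be corrected by the Krull--Schmidt theorem. A last short subsection answers Whyte's question whether the affine structure group of $\R^n$ is rigid.

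\subsection{Acknowledgments}

Several ideas are borrowed. The comparison of holonomy groups up to Hausdorff distance, and the use of rescaling and differentiation to obtain it, come from \cite{Wh}. The maps of flats are a form of the boundary maps of \cite{FM,EFW,O}. The special role of the smallest weight is familiar from Heintze groups \cite{CS}. Invariant measures on spaces of quasi-isometries go back to Shalom \cite{Sh}, and the use of the Mautner phenomenon to pass from one unipotent flow to another is standard in homogeneous dynamics.

\subsection{Notation}

Lie groups carry left invariant Riemannian metrics, and their subgroups are closed and connected unless we say otherwise. Gothic letters denote Lie algebras, and primes denote objects attached to the second of two groups. For $x$ in a simply connected nilpotent group, $|x|$ is the distance to the identity. It is polynomially comparable to $\|\log x\|$. An element depending on $x$ is \textbf{negligible} if its length is bounded by a polynomial in $\log(2+|x|)$.

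We often use that a bounded exponential polynomial with real exponents is constant, as is a polynomial which is negligible or is bounded on a halfspace.

\section{Nilpotent Bundles}\label{sec:bundles}

\begin{defn}
Let $W$ be a vector space. A \textbf{group over $W$} is a triangulable group $G$ with a surjective homomorphism $\pi:G\to W$, the \textbf{height}, whose kernel $N$ acts unipotently on $\fr g$. A \textbf{quasi-isometry over $W$} is a quasi-isometry $f:G\to G'$ with $\pi'f-\pi$ bounded.
\end{defn}

Fix a Cartan subgroup $C$; any two are conjugate. Then $G=NC$ and $\fr n=\bigoplus_{\alpha\in W^*}\fr n_\alpha$, with $\fr n_0=\fr n\cap\fr c$. We write $\alpha(g)$ for $\alpha(\pi g)$. If $B\subset N$ is normal in $G$, then $\fr b$ is the sum of its weight spaces, and $G/B$ is a group over $W$ with Cartan subgroup $CB/B$.

Since $G'$ is uniformly contractible, $f$ is at bounded distance from a Lipschitz map. After a further bounded change and a translation we may, and always do, assume that $f$ is Lipschitz, that $\pi'f=\pi$, and that $f(1)=1$. We treat the coarse inverse $\bar f$ in the same way. Paths in fibers go to paths in fibers, so
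\begin{equation}\label{lip}
|f(g)\inv f(gx)|\le K|x|\qquad(g\in G,\ x\in N).
\end{equation}
Put $f_g(x)=f(g)\inv f(gx)$. The closure $\Omega$ of $\{f_g\}$ in the compact-open topology is a compact right $G$-space. Its elements, the \textbf{limits} of $f$, are quasi-isometries over $W$ with the same constants. ``Uniform'' bounds below are independent of base points and of the element of $\Omega$.

\subsection{Flats}

Choose $w\in W$ at which the weights of $G$ and $G'$, together with $0$, take distinct values. Choose $T\in\fr c$ over $w$. Let $\fr n_+$ and $\fr n_-$ be the sums of the $\fr n_\alpha$ with $\alpha(w)>0$ and $\alpha(w)<0$, and put $S_\pm=N_\pm C$. A \textbf{flat} is a coset $gC$. Multiplication $N_-\times N_+\times N_0\to N$ is a polynomial map with polynomial inverse. Thus the space of flats $G/C=N/N_0$ is an affine space in which $N_+$ and $N_-$ embed as closed subsets.

Call $(g_t)_{t\in\Z}$ \textbf{vertical} if its steps are bounded and $\pi(g_t)=\pi(g_0)+tw$.

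\begin{lemma}\label{shadow}
A vertical sequence stays near a unique flat, at a distance bounded in terms of its step size. If two vertical sequences have the same heights and $|g_t\inv h_t|$ grows at most polynomially as $t\to\pm\infty$, then their flats lie in one coset of $S_\pm$.
\end{lemma}

\begin{proof}
For existence, induct on $\dim N$. Let $Z\subset N$ be a one dimensional normal subgroup of $G$, of weight $\alpha$. By induction we may assume, after a bounded change and a translation, that $g_t\in ZC$. If $\alpha=0$ then $Z\subset C$. Otherwise write $g_t=z_tc_t$ with $z_t\in Z\cong\R$. Then $|z_{t+1}-z_t|=O(e^{\alpha(g_t)})$. So $z_t$ has a limit $z$ at the end where $\alpha(g_t)\to-\infty$, and $|z_t-z|=O(e^{\alpha(g_t)})$. This says that $g_t$ stays near $zC$.

Now suppose $g_t$ and $h_t$ stay near $gC$ and $hC$, where $g$ and $h$ have the height of $g_0$. Up to bounded errors $g_t=ge^{tT}a_t$ and $h_t=he^{tT}b_t$, where $a_t,b_t\in N_0$ have length $O(1+|t|)$ in $C$. If $g_t\inv h_t$ grows polynomially as $t\to+\infty$, then so does $e^{-tT}g\inv he^{tT}$. Hence $\log(g\inv h)$ has no component in $\fr n_-$, and $gS_+=hS_+$. The other end is the same, and uniqueness follows from $S_+\cap S_-=C$.
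\end{proof}

\begin{lemmadef}\label{flats}
There is a unique bijection $\phi=\phi_f:G/C\to G'/C'$, the \textbf{map of flats}, such that $f(gC)$ is at uniformly bounded Hausdorff distance from $\phi(gC)$. It is jointly continuous in $f\in\Omega$ and $g$. Moreover:
\begin{enumerate}
\item Two flats lie in one coset of $S_\pm$ if and only if their images lie in one coset of $S'_\pm$.
\item Let $\hat f$ be uniformly close to $f$, with $\hat f(g)\in\phi(gC)$ and $\pi'\hat f=\pi$. For $x\in N_\pm$ we have $\hat f(gx)=\hat f(g)\,x'c$, where $x'\in N'_\pm$ and $c\in N'_0$ is negligible, uniformly in $g$.
\end{enumerate}
\end{lemmadef}

\begin{proof}
Let $\phi(gC)$ be the flat of the sequence $f(ge^{tT})$. For $c\in C$ the sequence $f(ge^{tT}c)$ has the same flat. So does $f(gce^{tT})$, by \eqref{lip} and Lemma \ref{shadow}, since $gce^{tT}$ and $ge^{tT}c$ differ by an element of $N_0$ of polynomial size. Thus $\phi$ is well defined and $f(gC)$ lies uniformly near $\phi(gC)$. By uniqueness $\phi_{\bar f}$ is inverse to $\phi$, which gives the Hausdorff bound. Uniqueness and compactness give continuity. If $x\in N\cap S_\pm$, then $e^{-tT}xe^{tT}$ grows at most polynomially as $t\to\pm\infty$, and (1) follows.

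By (1), $\hat f(g)\inv\hat f(gx)$ lies in $S'_\pm\cap N'=N'_\pm N'_0$. Conjugation by a power of $e^T$ shows that $x$ is a product of $O(\log(2+|x|))$ bounded elements of $S_\pm$. Hence $x'c$ is a product of as many bounded elements of $S'_\pm$. Project to $S'_\pm/N'_\pm=C'$ to see that $c$ is negligible.
\end{proof}

\subsection{Preserved subgroups}

\begin{defn}
Let $B\subset N$ and $B'\subset N'$ be normal in $G$ and $G'$. We say $B$ is \textbf{preserved}, with \textbf{partner} $B'$, if $f(gB)$ is at uniformly bounded Hausdorff distance from $f(g)B'$ for all $g$.
\end{defn}

In this case every limit of $f$ preserves $B$, and $f$ induces a quasi-isometry $G/B\to G'/B'$ over $W$. Preimages of subgroups preserved by the induced map are preserved. So are intersections of preserved subgroups, since $N'/(B_1'\cap B_2')\to N'/B_1'\times N'/B'_2$ is proper. Lemma \ref{shadow} in $G'/B'$ shows that $\phi$ takes flats which agree modulo $B$ to flats which agree modulo $B'$. In particular, $x\in B$ implies $x'\in B'$ in Lemma \ref{flats}(2).

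The restriction of $f_g$ to $B$ is uniformly close to a map $F_g:B\to B'$ with $F_g(1)=1$. These \textbf{fiber maps} are uniform coarse equivalences of geodesic spaces, hence uniform quasi-isometries. Since $gb$ is at a fixed distance from $gbg\inv$,
\begin{equation}\label{parallel}
F_g\ \text{ is at finite distance from }\ \Ad(f(g))\inv\circ F_1\circ\Ad(g).
\end{equation}

Let $\fr h$ be the set of elements of $\fr n_0$ which commute with $\fr n_++\fr n_-$. It is the largest ideal of $\fr g$ contained in $\fr n_0$. Write $H=H(G)$ for the corresponding subgroup.

\begin{lemma}\label{hyper}
Two quasi-isometries which commute with height and have the same map of flats are close modulo $H'$, with a bound depending only on their constants. In particular $H$ is preserved, with partner $H'$.
\end{lemma}

\begin{proof}
Write $\hat f_2(g)=\hat f_1(g)c$ with $c\in N_0'$. For $y$ in the unit ball of $N'_\pm$, the flat $\hat f_1(g)yC'$ passes near $f_1(g)$. Its preimage passes near $g$, so it also passes near $f_2(g)$. Thus $c\inv yC'$ lies in a fixed compact set of flats, and $c\inv yc$ is bounded. The representation of $N_0'$ on $\fr n'_++\fr n'_-$ is unipotent with kernel $H'$, so $c$ is bounded modulo $H'$. For the last statement, note that left translation by $h\in H$ fixes every flat. Compare $f$ with $f(h\,\cdot)$, and do the same for $\bar f$.
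\end{proof}

\subsection{Holonomy}

All representations in this subsection are triangular over $\R$, and $N$ and $N'$ act unipotently.

\begin{defn}
Representations $\rho$ of $G$ and $\rho'$ of $G'$ are \textbf{matched} by a linear isomorphism $\Phi$ if the maps $\rho'(f(g))\inv\Phi\rho(g)$ and their inverses are bounded.
\end{defn}

Direct sums of matched pairs are matched. We always add to $\rho$ and $\rho'$ a fixed faithful diagonal representation of $W$. The \textbf{kernels} of the pair are then subgroups of $N$ and $N'$.

\begin{lemma}\label{image}
If $\rho$ and $\rho'$ are matched, then $\Phi$ conjugates $\rho(G)$ onto $\rho'(G')$. The kernel $M$ is preserved with partner the kernel $M'$, and modulo $M'$ the map $f$ is at bounded distance from the resulting isomorphism $G/M\to G'/M'$ over $W$.
\end{lemma}

\begin{proof}
Take $\Phi$ to be the identity of $V$. The group $\rho'(N')$ is unipotent, so by Chevalley's theorem it is the stabilizer of a vector $v$ in a rational representation of $GL(V)$. Let $X\in\fr g$ and $X'\in\fr g'$ have the same height. Since $f(e^{tX})\in e^{tX'}N'$, the exponential polynomial
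$$\rho(e^{-tX})\rho'(e^{tX'})v=\rho(e^{tX})\inv\rho'(f(e^{tX}))v$$
is bounded, hence equal to $v$. Thus $\rho(e^{tX})\in\rho'(G')$. By symmetry the images agree. The common image is closed in $GL(V)$, and the rest follows.
\end{proof}

\begin{lemma}\label{holonomy}
Let $B$ be preserved.
\begin{enumerate}
\item The adjoint representations on $\fr b\ab=\fr b/[\fr b,\fr b]$ and $(\fr b')\ab$ are matched.
\item Let $D$ and $D'$ be central in $B$ and $B'$ and normal in $G$ and $G'$. Suppose that for $x\in D$ the element $f_g(x)$ is negligible modulo $D'$, uniformly in $g$, and likewise for $\bar f$. Then the adjoint representations on $\fr d$ and $\fr d'$ are matched.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The asymptotic cones of $B$ and $B'$ are Carnot groups with first layers $\fr b\ab$ and $(\fr b')\ab$ \cite{Pa1}. The fiber maps induce uniformly bilipschitz maps of cones, for which \eqref{parallel} is an equality. By Pansu's theorem \cite{Pa2} the map induced by $F_1$ has a derivative at some point, and it is a graded isomorphism. Its conjugates as in \eqref{parallel} are derivatives of the maps induced by the $F_g$, so they are uniformly bilipschitz. Let $\Phi$ be its restriction to the first layer.

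(2) Identify $D$ and $D'$ with their Lie algebras. For $b\in B$ and $x\in D$ write $F_g(bx)=F_g(b)\lambda_g(b,x)r$, with $\lambda_g(b,x)\in D'$ and $r\in B'$ negligible. As $D'$ is central in $B'$,
$$\lambda_g(b,x+y)=\lambda_g(b,x)+\lambda_g(bx,y)+O\big(\sqrt{1+\|x\|+\|y\|}\big).$$
So the supremum $m(r)$ of $\|\lambda_g(b,x)\|$ over $g$, $b$ and $\|x\|\le r$ satisfies $m(2r)\le 2m(r)+O(\sqrt r)$ for $r\ge1$. Hence $m(r)=O(r)$. The limits of $\lambda_g(1,tx)/t$ as $t\to\infty$, along a fixed ultrafilter, are therefore uniformly Lipschitz maps $\fr d\to\fr d'$. The same construction for $\bar f$ gives their inverses, and \eqref{parallel} is again an equality in the limit. Let $\Phi$ be a derivative of the limit for $g=1$, which exists by Rademacher's theorem.
\end{proof}

\section{The Structure of the Fiber}\label{sec:fiber}

In this section we prove:

\begin{theorem}\label{structure}
Let $G$ and $G'$ be quasi-isometric over $W$. Then some quasi-isometry over $W$ has a matched pair whose kernels have the following property: for $\alpha\ne0$, the spaces $\fr m_\alpha$ and $\fr m'_\alpha$ are central in $\fr m$ and $\fr m'$.
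\end{theorem}

\subsection{Preserved lines}

We use Moore's form of the Mautner phenomenon \cite{Mo}. For a triangulable group it says that a vector in a unitary representation which is fixed by $\exp\R X$ is fixed by the normal subgroup whose Lie algebra is the ideal generated by $[X,\fr g]$. In particular a vector fixed by $C$ is fixed by $G$.

\begin{proposition}\label{line}
Let $M\ne1$ be preserved, with $M\cap H=1$. Then some limit of $f$ preserves a one dimensional subgroup of $M$.
\end{proposition}

\begin{proof}
Passing to partners gives $M'\cap H'=1$. Among the non-zero weights of $\fr m$ and $\fr m'$ choose $\alpha$ with $|\alpha(w)|$ least. The inverse of a limit of $\bar f$ is a limit of $f$, up to translation and bounded distance. So after changing the sign of $w$ and exchanging the groups if necessary, we may assume $\alpha(w)>0$ and $\fr m_\alpha\ne0$. As $G$ is amenable, $\Omega$ carries an ergodic invariant probability measure $\mu$. Replace $\Omega$ by its support, and let $f$ range over $\Omega$.

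\smallskip
\textbf{Step 1: cocycles along eigenvectors.}
Let $Y\in\fr m$ be an eigenvector of $C$ of weight $\beta\ne0$, say $Y\in\fr n_\pm$. Choose $g'\in\phi(gC)$ of the same height as $g$, and define $\gamma=\gamma_Y(s,g)\in M'\cap N'_\pm$ by
$$\phi(ge^{sY}C)=g'\gamma C'.$$
If $c\in C$ and $e^{\beta(c)}\ge|s|$, then the flat $ge^{sY}C$ passes near $gc$. Every point $g'c'$, $c'\in C'$, is near $f(gc)$ for some $c$ of the same height as $c'$. Therefore
\begin{equation}\label{box}
(c')\inv\gamma_Y(s,g)\,c'\ \text{ is uniformly bounded when }\ e^{\beta(c')}\ge|s|.
\end{equation}
In particular $\gamma$ has a bounded orbit under conjugation by $N_0'$. It thus commutes with $N'_0$, and does not depend on the choice of $g'$. It is a continuous function $\gamma_Y(s,f_g)$ of $s$ and $f_g\in\Omega$. Directly from the definition,
\begin{align}
\gamma_Y(s+t,f)&=\gamma_Y(s,f)\,\gamma_Y(t,f_{\exp sY}),\label{cocycle}\\
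\gamma_Y(s,f_c)&=(c')\inv\gamma_Y(se^{\beta(c)},f)\,c'\qquad(\pi'c'=\pi c).\label{scaling}
\end{align}

\smallskip
\textbf{Step 2: the smallest weight.}
Let $X\in\fr m_\alpha$ be an eigenvector of $C$, and let $\xi(s,f)$ be the $\fr m'_\alpha$ component of $\log\gamma_X(s,f)$. By \eqref{box} and the choice of $\alpha$, the other components are uniformly $o(s)$ as $s\to0$. Also by the choice of $\alpha$, the identity \eqref{cocycle} holds additively for $\xi$.

Suppose $e^{\alpha(c')}\le|s|$. Divide the interval between $0$ and $s$ into at most $2|s|e^{-\alpha(c')}$ pieces of length at most $e^{\alpha(c')}$, and apply \eqref{box} to each. This gives
$$\|e^{\alpha(c')}\Ad(c')\inv\xi(s,f)\|=O(|s|).$$
The vector on the left is a polynomial in $\log c'$ which is bounded on a halfspace, so it equals $\xi(s,f)$. Thus $C'$ acts on $\xi$ by $e^\alpha$, and $\xi$ is Lipschitz in $s$.

By Fubini's theorem $\frac{d}{ds}\xi(s,f)$ exists at $s=0$ for $\mu$-almost every $f$. By \eqref{scaling} this bounded function of $f$ is $C$-invariant. So it is $G$-invariant, and equal almost everywhere to a constant $X'$. Integration and continuity give $\xi(s,f)=sX'$ on all of $\Omega$. The curve $\gamma_X(\cdot,f)$ then has constant logarithmic derivative, so $\gamma_X(s,f)=e^{sX'}$.

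\smallskip
\textbf{Step 3: a normal line.}
The ideal generated by $X$ lies in $\fr m$ and contains a one dimensional ideal $\R Z$. The vector $Z$ is central in $\fr n$, and its weight $\beta$ is non-zero because $M\cap H=1$. Computing $\phi(e^{sX}e^{tZ}C)$ in both orders gives
$$\gamma_Z(t,f_{\exp sX})\,C'=e^{-sX'}\gamma_Z(t,f)\,e^{sX'}C'.$$
The left side is bounded in $s$ and the right side is polynomial. Hence $\gamma_Z(t,\cdot)$ is invariant under $\exp\R X$. Since $X\in[X,\fr g]$, Moore's theorem shows that it is invariant under $\exp\R Z$. Now \eqref{cocycle} gives $\gamma_Z(t,f)=e^{tZ'(f)}$, with $Z'$ continuous on $\Omega$.

By \eqref{scaling}, $Z'(f_c)=e^{\beta(c')}\Ad(c')\inv Z'(f)$. This is a bounded exponential polynomial in $\log c'$, so it is constant. Thus $Z'(f)$ is an eigenvector of $C'$ and a $C$-invariant function of $f$. It is therefore a constant $Z'\in\fr m'$, which is non-zero because $\phi$ is injective.

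We claim $Z'$ is central in $\fr n'$. Given $y_1',y_2'\in N'$, choose $y_i\in N$ with $\phi(y_iC)=y_i'C'$. By Lemma \ref{flats}(2), $f(y_ie^{tZ})$ differs from $y_i'e^{tZ'}$ by a right factor which is negligible in $t$. The points $y_1e^{tZ}$ and $y_2e^{tZ}$ remain at a fixed distance. So $e^{-tZ'}(y_1')\inv y_2'e^{tZ'}$ is negligible, hence constant, as claimed.

It follows that $\R Z'$ is an ideal and that $\phi(e^{tZ}gC)=e^{tZ'}\phi(gC)$. By Lemma \ref{hyper}, $f(e^{tZ}g)$ and $e^{tZ'}f(g)$ are uniformly close modulo $H'$. They are also uniformly close modulo $M'$. As $M'\cap H'=1$ they are uniformly close, and $\exp\R Z$ is preserved.
\end{proof}

\begin{proposition}\label{abelian}
Some quasi-isometry over $W$ has a matched pair whose kernels satisfy $[\fr m,\fr m]\subset\fr h$ and $[\fr m',\fr m']\subset\fr h'$.
\end{proposition}

\begin{proof}
Among all quasi-isometries $f:G\to G'$ over $W$ and all preserved subgroups $A\supset H$ with $A/H$ Abelian, choose a pair with $\dim A$ largest. The group $A'/H'$ is quasi-isometric to $A/H$, so it too is Abelian by Pansu's theorem. By Lemma \ref{holonomy}(1), applied in $G/H$, the representations on $\fr a/\fr h$ and $\fr a'/\fr h'$ are matched. Their kernel $M$ contains $A$, and $[\fr m,\fr a]\subset\fr h$. It suffices to show $M=A$.

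Define $A_1$ by $A_1/A=(M/A)\cap H(G/A)$. It is preserved, and $\fr a_1=\fr a+(\fr a_1)_0$. Let $p,q\in(\fr a_1)_0$ and $Y\in\fr n_\alpha$ with $\alpha\ne0$. Then $[q,Y]\in\fr a$, and so $[p,[q,Y]]\in\fr h\cap\fr n_\alpha=0$. Thus $[p,q]$ commutes with every such $Y$, that is, $[p,q]\in\fr h$. So $A_1/H$ is Abelian, and $A_1=A$ by maximality.

If $M\ne A$, Proposition \ref{line} now applies to $M/A$ in $G/A$. Lifting a sequence of base points to $G$ and passing to a subsequence, we get a limit of $f$ which preserves a subgroup $A_2$ with $A\subset A_2\subset M$ and $\dim A_2/A=1$. Then $A_2/H$ is Abelian, contrary to maximality.
\end{proof}

\subsection{Opposite weights}

It remains to remove from the kernel any pair of opposite weight vectors whose bracket is a non-zero element of $\fr h$. The map of flats does not see such a bracket directly. We detect it by following the quasi-isometry around a commutator.

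\begin{proof}[Proof of Theorem \ref{structure}]
Take $f$ and a matched pair as in Proposition \ref{abelian}, and add matched summands until the common image has the largest possible dimension. Call the kernels $M$ and $M'$, and put $M_\pm=M\cap N_\pm$ and $M_0=M\cap N_0$. Since $[\fr m,\fr m]\subset\fr h\subset\fr n_0$, the groups $M_\pm$ are Abelian and commute with $M_0$. The commutator $M_+\times M_-\to M_0$ is bilinear, with values central in $M$. The same holds for $M'$. By symmetry it suffices to derive a contradiction from $[\fr m_+,\fr m_-]\ne0$.

Let $R_1\supset M_0$ be the centralizer of $M_+\cup M_-$ in $M$. Let $E$ be the normal subgroup of $G$ generated by $M_+\cup M_-$. Its centralizer $R$ in $M$ is the intersection of the conjugates of $R_1$, and contains $[M,M]$.

\smallskip
\textbf{Step 1: linearity modulo $R_1'$.}
Fix $g\in G$ and a point $g'\in\phi(gC)$ of the same height, uniformly near $f(g)$. Since $M$ is preserved, the map $m\mapsto(g')\inv f(gm)$ is uniformly close to a map $F:M\to M'$ with $F(1)=1$ and $\phi(gmC)=g'F(m)C'$. The flats $gmC$ are parametrized by $M/M_0=M_+\times M_-$. By Lemma \ref{flats}(1), $\phi$ is a product $\phi_+\times\phi_-$ of homeomorphisms in these coordinates. We write $M_\pm$ additively.

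For $m,x\in M_+$ and $y\in M_-$, put $x'_m=\phi_+(m+x)-\phi_+(m)$ and $y'=\phi_-(y)$. Apply Lemma \ref{flats}(2) to the four sides of the commutator $[x,y]$, starting at $m$. The four displacements are $x'_m$, $y'$ and their inverses. The errors lie in $M_0'$ and commute with them. Hence, for fixed $m$ and $x$,
$$F(m[x,y])=F(m)\,[x'_m,y']\,c,\qquad c\text{ negligible in }y.$$
As $[x,y]$ is central in $M$, the points $F(m[x,y])$ and $F([x,y])$ are at a distance bounded independently of $y$. So $[x'_m-x'_0,y']$ is negligible in $y$. The element $y'$ ranges over all of $M'_-$, and $|y|=O(1+|y'|)$ because $F$ is a quasi-isometry and $(y')\inv F(y)$ is negligible. Thus the linear function $y'\mapsto[x'_m-x'_0,y']$ is negligible, and so vanishes. This says that $\phi_+$ is additive modulo $R_1'$.

If $x\in R_1$, the displayed formula shows in the same way that $[x'_0,y']$ vanishes, so $\phi_+(x)\in R_1'$. The same arguments apply to $\phi_-$. Therefore $F$ induces a homomorphism $M/R_1\to M'/R'_1$.

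\smallskip
\textbf{Step 2: linearity modulo $R'$.}
Choose $y_1,\dots,y_k\in N'$ with $R'=\bigcap y_iR_1'y_i\inv$. Given $g$, there are uniformly bounded $n_i\in N$ with $\phi(gn_iC)=f(g)y_iC'$. Apply Step 1 at $gn_i$ and $f(g)y_i$. It shows that, modulo $y_iR_1'y_i\inv$, the fiber map $F_g:M\to M'$ is uniformly close to a homomorphism which kills $R$. Hence modulo $R'$ it is uniformly close to a linear map $\Lambda_g:M/R\to M'/R'$.

The same holds for $\bar f$. So $R$ is preserved, and the $\Lambda_g$ are uniformly bilipschitz isomorphisms. By \eqref{parallel}, $\Lambda_g=\Ad(f(g))\inv\Lambda_1\Ad(g)$. By Lemma \ref{image}, $\Lambda_1$ takes each $G$-invariant subspace $B/R$ to a $G'$-invariant subspace $B'/R'$. Then so does every $\Lambda_g$, with the same image. Hence every such $B$ is preserved.

\smallskip
\textbf{Step 3: a new matched pair.}
Finitely many conjugates of $\fr m_\pm$ under $N$ span $\fr e$, and $E$ is two-step nilpotent. So each $x\in E$ is a product of a bounded number of factors, each of which is either a bounded element of $N$ or an element of $M_\pm$ of size polynomial in $|x|$. By Lemma \ref{flats}(2), $f_g(x)$ is negligible modulo $E'$. Likewise for $\bar f$. In particular $\Lambda_1$ takes $ER/R$ into $E'R'/R'$.

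Since $[\fr m_+,\fr m_-]\ne0$, the space $ER/R$ is non-zero. It contains a $G$-invariant line $B/R$, and $\fr b=\fr r+\R X$ with $X\in\fr e\setminus\fr r$. The normal subgroup $D=B\cap E$ is central in $B$, because $\fr r$ commutes with $\fr e$ and $\fr d=(\fr r\cap\fr e)+\R X$. In the same way $D'=B'\cap E'$ is central in $B'$. For $x\in D$ the element $f_g(x)$ is bounded modulo $B'$ and negligible modulo $E'$, hence negligible modulo $D'$, and likewise for $\bar f$.

By Lemma \ref{holonomy}(2) the representations on $\fr d$ and $\fr d'$ are matched. But $M$ acts non-trivially on $\fr d$, since $X\notin\fr r$. Adding this summand enlarges the common image, a contradiction.
\end{proof}

\section{Nilpotent Groups over a Quotient}\label{sec:quotient}

We use the conjugacy of maximal split tori in the following form \cite{BT}. Given two Abelian, $\R$-diagonalizable subalgebras of the Lie algebra of a real linear algebraic group, one of them can be conjugated by an element of the identity component so as to commute with the other.

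\subsection{A relative form of Theorem N}

\begin{lemma}\label{marking}
Let $p:N\to P$ and $p':N'\to P$ be surjections of simply connected nilpotent groups, with kernels $M$ and $M'$. Let $F:N\to N'$ be a quasi-isometry with $p'F$ at bounded distance from $p$. Then there is an isomorphism $\Theta:\fr n\to\fr n'$ which takes $\fr m$ to $\fr m'$ and induces the identity on $\fr p\ab$.
\end{lemma}

\begin{proof}
If $P=1$ this is Theorem N, so assume $P\neq1$. Let $\fr n_1$, $\fr n_1'$ and $\fr p_1$ be the products of $\fr n$, $\fr n'$ and $\fr p$ with $\R$. Call the new coordinate $s$, and let $\chi_1,\dots,\chi_d$ be a basis of $(\fr p\ab)^*$. Let $c$ bound the nilpotency classes of $\fr n_1$ and $\fr n_1'$, take $k>2c+4$, and let $I$ be the augmentation ideal of the enveloping algebra $U(\fr p_1)$. Consider the following $\fr p_1$-modules:
\begin{itemize}
\item $V_0=U(\fr p_1)/I^k$;
\item $V_i=\R[t]/(t^{k_i})$ for $1\le i\le d$, where $y$ acts as $s(y)t+\chi_i(y)t^2$;
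\item $V_{d+i}=\R[t]/(t^{k_{d+i}})$ for $1\le i\le d$, where $y$ acts as $\chi_i(y)t+s(y)t^2$.
\end{itemize}
Choose the $k_j\ge k$ so that the dimensions are all different. Each $V_j$ is a cyclic module over a local algebra, so it is indecomposable, and $I^cV_j\ne0$. The graded algebra $\bigoplus I^j/I^{j+1}$ is the enveloping algebra of the graded Lie algebra of $\fr p_1$, and has no zero divisors. Hence $y^2$ acts non-trivially on $V_0$ for every non-zero $y\in\fr p_1$.

Let $V=\bigoplus V_j$, and let $V'$ be a second copy. Extend $F$ to $N_1$ by the identity on $\R$. The map $vn\mapsto vF(n)$ is a quasi-isometry between the nilpotent groups $V\rtimes N_1$ and $V'\rtimes N_1'$. Indeed it takes a step $v_0\in V$ at $vn$ to the step $p'(F(n))\inv p(n)v_0$, so it is coarse Lipschitz, as is the analogous coarse inverse. By Theorem N we may identify
$$V\rtimes\fr n_1=V'\rtimes\fr n_1'.$$

The projections onto $V$ and $V'$ are diagonalizable derivations. After changing the identification they commute, so that
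$$V=(V\cap V')\oplus(V\cap\fr n_1'),\qquad \fr n_1=(\fr n_1\cap V')\oplus(\fr n_1\cap\fr n_1').$$
An element $y\in\fr n_1\cap V'$ has $(\ad y)^2=0$, so it maps to zero in $\fr p_1$. Thus $\fr n_1\cap\fr n_1'$ maps onto $\fr p_1$. It follows that $V\cap\fr n_1'$ is a direct summand of the module $V$ which is killed by $I^c$. By the Krull--Schmidt theorem it is zero. Hence $V=V'$.

We obtain an isomorphism $\Theta:\fr n_1\to\fr n_1'$ compatible with the two modules. As $V$ is faithful, $\Theta$ takes $\fr m$ to $\fr m'$. It induces an automorphism $\sigma$ of $\fr p_1$ with $\sigma^*V\cong V$, and so $\sigma^*V_j\cong V_j$ for all $j$.

For $1\le i\le d$, such an isomorphism normalizes the space of operators $\R t+\R t^2$. It therefore induces an algebra automorphism $t\mapsto at+bt^2$ with $a\ne0$. Since $(at+bt^2)^2$ must also lie in that space, $b=0$. Thus $s\sigma=as$ and $\chi_i\sigma=a^2\chi_i$. From $V_{d+i}$ we get in the same way $s\sigma=a^4s$. So $a=1$, and $\Theta$ restricts to the required map on $\ker s=\fr n$.
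\end{proof}

\subsection{Matching the weights}

\begin{proof}[Proof of Theorem \ref{fibered}]
Take $f$, $M$ and $M'$ from Theorem \ref{structure}. Identify $G/M$ with $G'/M'$ by Lemma \ref{image}. Call this group $Q$, and put $P=N/M=N'/M'$. Conjugate $C'$ so that $C$ and $C'$ have the same image in $Q$. The weight gradings are given by linear maps $\tau$ and $\tau'$ from $W$ to the diagonalizable derivations of $\fr n$ and $\fr n'$, and they induce the same grading of $\fr p$.

By Lemma \ref{holonomy}(1), the representations on $\fr m\ab$ and $(\fr m')\ab$ are matched by some $\Phi$. They factor through $Q$. Lemma \ref{image}, applied to their sum with the pair defining $Q$, shows that $\Phi$ is an isomorphism of $Q$-modules. In particular it is an isomorphism of graded $\fr p$-modules.

Let $\Theta$ be given by Lemma \ref{marking}, and use it to regard $\tau'$ as a second grading of $\fr n$. We first arrange that $\tau$ and $\tau'$ commute. Let $\mathcal A$ be the algebraic group of automorphisms of $\fr n$ which preserve $\fr m$ and the grading of $\fr p\ab$. Both $\tau$ and $\tau'$ take values in its Lie algebra, so they commute once $\tau'$ is conjugated by some $a$ in the identity component. The weight zero part of this Lie algebra, with respect to $\tau$, has the same image in $\mathrm{End}(\fr p\ab)$ as the whole. So we can multiply $a$ by an element centralizing $\tau$ to make it trivial on $\fr p\ab$. Changing $\Theta$ by $a$ then keeps the conclusions of Lemma \ref{marking}.

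Now $\tau-\tau'$ consists of commuting diagonalizable derivations. They vanish on $\fr p\ab$, and hence on $\fr p$. Let $\fr k$ be their common kernel and $U$ the sum of their other joint eigenspaces, so that $U\subset\fr m$. The space $U$ is spanned by vectors which have non-zero weight for $\tau$ or for $\tau'$. By Theorem \ref{structure} it is central in $\fr m$. Thus $U$ is a $\fr p$-module, and
\begin{equation}\label{split}
\fr n=U\rtimes\fr k,\qquad \fr m\ab=U\oplus(\fr m\cap\fr k)\ab .
\end{equation}

We claim that $(\fr m\ab,\tau)$ and $(\fr m\ab,\tau')$ are isomorphic as graded $\fr p$-modules. The map $\Theta$ induces an automorphism $\sigma$ of $\fr p$ and a compatible map $\theta:\fr m\ab\to(\fr m')\ab$. The automorphism $\sigma$ is unipotent, and it is graded because $\tau=\tau'$ on $\fr p$. The pair $(\sigma,\Phi\inv\theta)$ is an automorphism of $\fr m\ab\rtimes\fr p$ preserving both factors. Take the logarithm of its unipotent part, project to weight zero for $\tau$, and exponentiate. The result is a $\tau$-graded automorphism $(\sigma,\theta_1)$. Then $\theta\inv\Phi\theta_1$ is a $\fr p$-linear automorphism of $\fr m\ab$ which carries $\tau$ to $\tau'$. This proves the claim.

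The two gradings agree on $(\fr m\cap\fr k)\ab$. Cancelling this summand in \eqref{split} by the Krull--Schmidt theorem gives an isomorphism $(U,\tau)\to(U,\tau')$ of graded $\fr p$-modules. Together with the identity of $\fr k$, it defines an automorphism of $\fr n$ which carries $\tau$ to $\tau'$. Its composite with $\Theta$ is the isomorphism we want.
\end{proof}

\section{Applications}

\subsection{Polycyclic groups}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f:G_1\to G_2$ be a quasi-isometry. Apply Theorem H to the map $(g_1,g_2)\mapsto(\bar f(g_2),f(g_1))$ of $G_1\times G_2$. The resulting element of $GL(W_1\oplus W_2)$ must exchange the two summands. So it gives an isomorphism $W_1\to W_2$ over which $f$ is a quasi-isometry. Now apply Theorem \ref{fibered}.
\end{proof}

Corollary \ref{algebraic} follows at once.

\begin{proof}[Proof of Corollary \ref{discrete}]
The automorphisms $\varphi(v)|\varphi|(v)\inv$, $v\in\Z^k$, generate a group with compact closure $K$, possibly disconnected, which commutes with $|\varphi|$. Both $\Lambda\rtimes_\varphi\Z^k$ and $G=L\rtimes_{|\varphi|}\R^k$ are closed cocompact subgroups of $L\rtimes(\R^k\times K)$, so they are quasi-isometric. The group $G$ is triangulable and almost algebraic, with nilradical $L\times\ker|\varphi|$. It is unimodular because $\varphi$ preserves a lattice. Now apply Corollary \ref{algebraic}.
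\end{proof}

\textbf{Example: mapping tori.} Take $k=1$. The mapping tori of semisimple automorphisms $\varphi$ and $\varphi'$ are quasi-isometric if and only if some isomorphism $L\to L'$ conjugates $|\varphi|$ to a non-zero real power of $|\varphi'|$. For Abelian $L$ this is the condition on absolute Jordan forms from \cite{FM}.

For instance, let $L$ be the product of the Heisenberg groups of dimensions $5$ and $7$, and let $A\in SL_2(\Z)$ be hyperbolic. Let $\varphi$ act by $A$ on one symplectic plane of the first factor and by $A^2$ on one plane of the second. Let $\varphi'$ do the same with $A$ and $A^2$ exchanged. The two Lie groups have the same nilradical, the same Cartan subgroup and the same quotient $G/H$. But every automorphism of $L$ preserves the images of the two factors in $L\ab$, so the mapping tori are not quasi-isometric.

\begin{question}\label{open}
Can a unimodular triangulable group $G$ be quasi-isometric to $G^{ss}$ without being isomorphic to it?
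\end{question}

Cornulier's conjecture says no. Our argument does not decide this, because Theorem N is applied to a single fiber and does not see the unipotent part of the holonomy over $W$.

\subsection{Affine bundles}

Whyte asks in \cite{Wh} whether the structure group $(\R^n,\mathrm{Aff}(\R^n))$ is rigid. His rescaling argument, followed by an averaging, shows that it is.

An affine bundle over a connected graph is given by affine gluing maps $a_e$, one for each edge $e=(b,b')$, whose composite around any loop is a translation. An equivalence of two such bundles as coarse fibrations is a family of uniform quasi-isometries $f_b$ of $\R^n$ with $f_{b'}a_e$ uniformly close to $a'_ef_b$.

\begin{proposition}
If two affine bundles are equivalent as coarse fibrations, then they are equivalent by a family of affine maps.
\end{proposition}

\begin{proof}
Identify the fibers along a spanning tree. Each fiber becomes $\R^n$ with a norm depending on $b$, and the gluing maps become translations by vectors $v_e$ and $v_e'$. The $f_b$, which we may take to be Borel, are all at finite distance from one of them, $f$. So they have a common rescaled limit. A derivative $\Phi$ of this limit is uniformly bilipschitz for the norms at every $b$. There are balls $B_j$ of radii $r_j\to\infty$ such that $f-\Phi$ oscillates by $o(r_j)$ on $2B_j$.

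Let $m$ be an ultralimit of the averages over the $B_j$. It is a translation invariant mean. Since $B_j$ and $B_j+v$ differ in a fraction $O(1/r_j)$ of their volume, $m(f(\cdot+v)-f)=\Phi v$. Put $h_b(x)=\Phi x+m(f_b-f)$. Then
$$h_{b'}(x+v_e)-h_b(x)-v_e'=m\big(f_{b'}(\cdot+v_e)-f_b-v_e'\big),$$
which is uniformly bounded in the norm at $b'$.
\end{proof}

\end{document}
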